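\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks=true]{hyperref}
\usepackage[capitalize,nameinlink]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\lca}{\ensuremath{\mathsf{LCA}}}
\newcommand{\Occ}{\textsc{Occupied}}
\newcommand{\Jump}{\textsc{Jump}}
\newcommand{\Par}{\textsc{Parent}}
\newcommand{\Cmp}{\textsc{Compare}}
\newcommand{\Rank}{\textsc{Rank}}
\newcommand{\Pen}{\textsc{Penalized}}
\newcommand{\Match}{\textsc{Match}}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}:}

\title{Approximating Maximum Matching and Vertex Cover\\ in Logarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

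\begin{document}
\maketitle

\begin{abstract}
A logspace algorithm can store only a constant number of vertex names at a time. Logspace approximation schemes for maximum matching are known for sparse graph classes [Datta, Kulkarni, Mukherjee MFCS 2016]. For general graphs, to our knowledge, not even a constant approximation ratio was known.

We show that for every fixed $\eps>0$, a $(1-\eps)$-approximate maximum matching of an arbitrary graph can be computed deterministically in logarithmic space. We also compute a $(2+\eps)$-approximate minimum vertex cover in logarithmic space. This improves on the ratio $O(n^{\delta})$, for any fixed $\delta>0$, of [Biswas, Raman, Saurabh Algorithmica 2021].

The same construction gives a deterministic Local Computation Algorithm for $(2+\eps)$-approximate vertex cover with $\Delta^{O(1/\eps)}$ probes, where $\Delta$ is the maximum degree. Earlier algorithms with a polynomial dependence on $\Delta$ were randomized.

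Our proofs use a constant-degree expander on identifiers, which resembles the ID graphs used for lower bounds in [Brandt, Grunau, Rozho\v{n} PODC 2021].
\end{abstract}

\section{Introduction}

Maximum matching and minimum vertex cover have a common $2$-approximation algorithm: go through the edges and keep each edge whose endpoints are still free. This algorithm has to remember which vertices are taken, so it needs memory linear in the number $n$ of vertices. How much memory is really necessary? The standard benchmark is \emph{logarithmic space}, where the input is read-only, the output is write-only, and the working memory has $O(\log n)$ bits. Computing a maximum matching exactly is $\mathsf{NL}$-hard \cite{CSV84}, so it is natural to ask for an approximation. A systematic study of logspace approximation was carried out by Tantau \cite{Tan07}.

\paragraph{Approximation in Small Space}
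Datta, Kulkarni and Mukherjee \cite{DKM16} gave a logspace approximation scheme for maximum matching in bounded-degree graphs, planar graphs and other sparse classes. This left the case of general graphs open. There, Luby's parallel algorithm \cite{Lub86} yields a $2$-approximation in polylogarithmic space, and matching has a parallel approximation scheme \cite{FGHP93}. Kapralov et al.\ \cite{KMNT20} estimate the matching size within a constant factor using randomness and $O(\log^2 n)$ bits. For vertex cover, Biswas, Raman and Saurabh \cite{BRS21} obtain the ratio $O(n^{\delta}/\delta)$ with $O(\delta^{-1}\log n)$ bits, and the ratio $2$ with $O(\Delta\log n)$ bits on graphs of maximum degree $\Delta$.

\paragraph{Connections to Local Algorithms}
A natural way to save space is to simulate a distributed algorithm recursively. To find the state of a vertex after $t$ rounds, one computes the states of its neighbors after $t-1$ rounds, one neighbor at a time. For a $T$-round algorithm, this inspects $\Delta^{O(T)}$ vertices, as observed by Parnas and Ron \cite{PR07}. It also keeps one port number, that is, $\log \Delta$ bits, on the stack for each round. A constant approximation needs $\Omega(\log\Delta/\log\log\Delta)$ rounds \cite{KMW16}. Hence, the direct simulation uses nearly $\log^2\Delta$ bits and a number of probes that is superpolynomial in $\Delta$.

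\paragraph{ID Graphs}
Brandt, Grunau and Rozho\v{n} \cite{BGR21} faced a cost of the same kind when they derandomized local computation algorithms. A tree labeled with arbitrary identifiers takes many bits per node to describe, which made their union bound too weak. They fixed a constant-degree graph on the set of identifiers, the \emph{ID graph} (developed in parallel in \cite{BCG22}), and allowed only those labelings in which neighbors have adjacent identifiers. Each further node then costs $O(1)$ bits. Since the ID graph has no large independent set, their argument survives this restriction. We use an expander on identifiers, which resembles their graph and which we also call an ID graph, to make each round of a recursive simulation cost $O(1)$ bits.

\paragraph{Our Work in Logarithmic Space}
Our main result settles the case of general graphs.

\begin{restatable}{theorem}{matchingthm}\label{thm:matching}
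For every fixed $\eps>0$, there is a deterministic logspace algorithm that, given any graph, outputs a matching whose size is at least $1-\eps$ times the maximum.
\end{restatable}

For vertex cover we get the following. Under the Unique Games Conjecture, no constant ratio below $2$ can be achieved even in polynomial time, unless $\mathsf{P}=\mathsf{NP}$ \cite{KR08}.

\begin{restatable}{theorem}{coverthm}\label{thm:cover}
For every fixed $\eps>0$, there is a deterministic logspace algorithm that, given any graph, outputs a vertex cover whose size is at most $2+\eps$ times the minimum.
\end{restatable}

\paragraph{Our Work in the \lca{} Model}
A Local Computation Algorithm (\lca) \cite{RTVX11,ARVX12} reports the output of one vertex or edge after probing a small part of the graph. Randomized \lca{}s achieve constant approximations for matching and vertex cover with a number of probes polynomial in $\Delta$, in some cases up to a factor that is logarithmic in $n$ \cite{YYI09,KMNT20,Gha22}. The best deterministic bound we know of is $\Delta^{O(\log\Delta/\log\log\Delta)}$. It follows by simulating the distributed algorithm of \cite{BCS17}, and it is optimal for non-adaptive algorithms, even randomized ones \cite{ABGS25}. We show that for vertex cover and fractional matching, adaptivity alone is enough to get a polynomial bound.

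\begin{restatable}{theorem}{lcathm}\label{thm:lca}
For every $\eps\in(0,1]$, there is a deterministic \lca{} with probe complexity $\Delta^{O(1/\eps)}$, independent of $n$, that computes a $(2+\eps)$-approximate minimum vertex cover and a $(2+\eps)$-approximate maximum fractional matching.
\end{restatable}

We have not optimized the constants, and those hidden in the exponents are very large. Our rounding to an integral matching uses a global search, so it does not give an \lca. It would be interesting to find a deterministic \lca{} for integral approximate matching with $\Delta^{O(1)}$ probes. We also leave open whether a \emph{maximal} matching can be found in logarithmic space.

\paragraph{Further Related Work}
Evaluating a recursion of logarithmic depth with one register and $O(1)$ stack bits per level is the method behind Reingold's connectivity algorithm \cite{Rei08}, which builds on the zig-zag product \cite{RVW02}. We follow this method. Allocating space through requests and grants along an expander is familiar from network routing \cite{ALM96,Pip96}. Recursions in which looking $k$ rounds back may cost a factor $2^{O(k)}$ appear in the randomized \lca{}s of \cite{KMNT20,Gha22,MRRS26}. The step from a constant ratio to $1-\eps$ is McGregor's \cite{McG05}, and we only check that it runs in logarithmic space. The new part of this paper is the deterministic process of \cref{sec:process} and its evaluation in \cref{sec:evaluation}.

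\section{Our Method in a Nutshell}

We first describe the ideas informally.

\paragraph{Weights as Identifiers}
We start from a multiplicative weights process with $O(\log\Delta)$ rounds. An edge gains weight while both of its endpoints are lightly loaded, and it may lose weight otherwise. The expensive step is computing the load of a vertex, which is a sum over $\Delta$ edges.

We avoid this sum by writing weights in unary. Every vertex owns a table of identifiers. An edge owns a number of \emph{tokens}, each of which occupies one identifier at each endpoint. The load of a vertex is the occupied fraction of its table. In every round the tables are refined, and tokens compete for the new identifiers. A token may only ask for identifiers that are \emph{adjacent to its own in an ID graph}. Thus, it interacts with $O(1)$ other tokens, each of which can be reached, and returned from, using $O(1)$ bits.

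\paragraph{Protecting Light Edges}
Our ID graph is an expander. At a lightly loaded vertex, most tokens therefore get most of what they ask for. This is not enough, because the edges of an optimal matching may own only a tiny fraction of the tokens. Those tokens could be the unlucky ones in every round.

To prevent this, each token counts how often it has been unlucky at each endpoint, and \emph{higher counters have priority}. Now the tokens whose counter is at least $k$ compete only with each other. We can apply expansion to this set, however small it is. It follows that the fraction of tokens that are unlucky $k$ times too often decays exponentially in $k$. This gives a guarantee for every single edge.

\paragraph{Comparing Counters}
A counter has $\Theta(\log\log\Delta)$ bits, which is too much to store once per round. However, we only need to compare counters. We add up the difference of two counters starting from the oldest round. When $k$ rounds remain, either the difference has absolute value at most $k$, or its sign is already decided. So a recursive call that goes $k$ rounds back needs only $O(k)$ stack bits, and the whole stack has $O(\log\Delta)$ bits.

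\subsection{Definitions}

\paragraph{Notation}
We write $[N]=\{1,\dots,N\}$, and logarithms are binary. The input is a simple graph $G=(V,E)$ with $n$ vertices and maximum degree at most $\Delta$, where $2\le\Delta\le n$. The edges at a vertex have distinct \emph{port numbers} in $[\Delta]$. A subgraph inherits its port numbers. In the logspace setting we take $\Delta=n$ and use the name of a neighbor as the port number of the edge leading to it. The size of a maximum matching is $\nu(G)$.

\begin{definition}[Fractional matching]
For $x\colon E\to\mathbb{R}_{\ge0}$, the \emph{load} of a vertex $v$ is $x(v)=\sum_{e\ni v}x(e)$. We call $x$ a \emph{fractional matching} if all loads are at most $1$. Its size is $|x|=\sum_e x(e)=\frac12\sum_v x(v)$.
\end{definition}

Every vertex cover is at least as large as every fractional matching.

\begin{definition}[Deterministic \lca]
A \emph{probe} specifies a vertex and a port number, and it returns the neighbor at that port, if there is one. A deterministic \lca{} knows $\Delta$, receives a vertex or an edge, makes probes, and reports the output of that vertex or edge. It keeps no state between queries, and all of its answers together must form a valid solution. Its \emph{probe complexity} is the largest number of probes used for one query.
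\end{definition}

\section{Preliminaries}

We use two standard facts about logarithmic space. A composition of constantly many logspace computable functions is logspace computable. Moreover, a logspace algorithm can run another one on all seeds of $O(\log n)$ bits and output the largest solution found.

We also use the following explicit expanders.

\begin{theorem}[Gabber and Galil \cite{GG81}, as stated in {\cite[Theorem 8.2]{HLW06}}]\label{thm:gg}
For a positive integer $q$, consider the $8$-regular multigraph on $\mathbb{Z}_q^2$ given by the permutations that map $(a,b)$ to
\[
(a+2b,\,b),\qquad (a+2b+1,\,b),\qquad (a,\,b+2a),\qquad (a,\,b+2a+1),
\]
and by their inverses. Apart from the eigenvalue $8$ of the constant vector, all eigenvalues of its adjacency matrix have absolute value at most $5\sqrt2$.
\end{theorem}

\section{Warm-up: The Process with Exact Loads}

The following standard multiplicative weights argument (cf.\ \cite{AHK12}) is the template for our main proof. Let $T=2\lceil\log\Delta\rceil$ and $y_0(e)=1/\Delta$ for every edge $e$. Call $v$ congested at time $t$ if $y_t(v)>1/2$. Set $y_{t+1}(e)=y_t(e)/2$ if an endpoint of $e$ is congested, and $y_{t+1}(e)=2y_t(e)$ otherwise.

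\begin{lemma}\label{lem:warmup}
The average $x=\frac1T\sum_{t=0}^{T-1}y_t$ is a fractional matching, and every edge has an endpoint $v$ with $x(v)>1/16$.
\end{lemma}
\begin{proof}
A load above $1/2$ is halved, and any other load is at most doubled. So every $y_t$ is a fractional matching. If an edge $e$ is halved $h$ times, then $2^{T-2h}/\Delta=y_T(e)\le1$, which gives $h\ge T/4$. One endpoint of $e$ is therefore congested at least $T/8$ times, and its average load exceeds $1/16$.
\end{proof}

The vertices of load above $1/16$ thus form a vertex cover of size at most $32|x|$. Evaluating this process recursively takes $\Delta^{O(\log\Delta)}$ probes and $O(\log^2 n)$ bits. Our goal is a process with the same kind of guarantee that never computes a load.

\section{A Fractional Matching Relative to an ID Graph}\label{sec:process}

In this section and the next, we prove the following statement.

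\begin{theorem}\label{thm:core}
To every port-numbered graph $G$ with degree bound $\Delta$ one can assign a fractional matching $x_G$ with the following properties.
\begin{enumerate}
\item Every edge has an endpoint $v$ with $x_G(v)>1/128$.
\item Each value $x_G(e)$ and each load $x_G(v)$ can be computed by a deterministic \lca{} with $\Delta^{O(1)}$ probes.
\item The function $G\mapsto x_G$ is computable in logarithmic space. Its values are integer multiples of $1/Q$ for an integer $Q=\Delta^{O(1)}$ that depends only on $\Delta$.
\end{enumerate}
\end{theorem}

Throughout, we use the absolute constants
\[
d=8^{174},\qquad m=d/8,\qquad \lambda=2^{-29},\qquad \eta=2^{10}\lambda^2=2^{-48}.
\]
Note that $2m=2^{520}$ is a power of $4$.

\paragraph{ID Graph}
The ID graphs of \cite{BGR21} have high girth and no large independent sets. Ours do not need the girth and are defined by spectral expansion.

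\begin{definition}[ID graph]
An \emph{ID graph} on $[N]$ is a list of permutations $\sigma_1,\dots,\sigma_d$ of $[N]$ such that the operator
\[
(Af)(z)=\frac1d\sum_{i=1}^d f(\sigma_i^{-1}(z))
\]
satisfies $\|Af\|_2\le\lambda\|f\|_2$ for every $f\colon[N]\to\mathbb{R}$ with $\sum_z f(z)=0$.
\end{definition}

\begin{lemma}[ID graph existence]\label{lem:existence}
For every power $N$ of $4$, there is an ID graph on $[N]$ such that all $\sigma_i$ and $\sigma_i^{-1}$ can be evaluated in space $O(\log N)$.
\end{lemma}
\begin{proof}
Identify $[N]$ with $\mathbb{Z}_q^2$ for $q=\sqrt N$. Take all $8^{174}$ products of $174$ of the eight permutations in \cref{thm:gg}. Then $A$ is the $174$th power of the normalized adjacency matrix. We have $(5\sqrt2/8)^6=(25/32)^3<1/2$, and hence $(5\sqrt2/8)^{174}<2^{-29}$. Each permutation is evaluated with constantly many additions and subtractions modulo $q$.
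\end{proof}

Let $S\subseteq[N]$. We call $z\in[N]$ \emph{$S$-overloaded} if $\sigma_i^{-1}(z)\in S$ for more than $m$ indices $i$. We call $z$ \emph{$S$-crowded} if $\sigma_i(z)$ is $S$-overloaded for more than $d/4$ indices $i$. The next lemma is the only place where we use expansion. It is important that its bound is proportional to $|S|$.

\begin{lemma}\label{lem:crowded}
If $|S|\le N/16$, then at most $\eta|S|$ identifiers are $S$-crowded.
\end{lemma}
\begin{proof}
Let $B$ be the set of $S$-overloaded identifiers, and let $\mu=|S|/N\le1/16$. For $z\in B$ we have $(A\mathbf{1}_S)(z)>m/d=1/8$, so $(A(\mathbf{1}_S-\mu))(z)>1/16$. Therefore
\[
|B|/256\le\|A(\mathbf{1}_S-\mu)\|_2^2\le\lambda^2\|\mathbf{1}_S-\mu\|_2^2\le\lambda^2|S|.
\]
There are exactly $d|B|$ pairs $(z,i)$ with $\sigma_i(z)\in B$. Each crowded $z$ appears in more than $d/4$ of them. So at most $4|B|\le2^{10}\lambda^2|S|$ identifiers are crowded.
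\end{proof}

\paragraph{The Token Process}
Let $N_0$ be the smallest power of $4$ that is at least $\Delta$. Set
\[
L=\log N_0+2,\qquad T=8L,\qquad N_t=N_0(2m)^t\quad(0\le t\le T).
\]
Then $T=O(\log\Delta)$ and $N_T=\Delta^{O(1)}$. We identify $[N_{t+1}]$ with $[N_t]\times[2m]$. At time $t$, the symbols $\sigma_i$ refer to the ID graph on $[N_t]$ from \cref{lem:existence}.

A \emph{cell} at time $t$ is a pair $(v,z)$ with $v\in V$ and $z\in[N_t]$. A \emph{token} of an edge $uv$ has two \emph{ends}. One of them occupies a cell of $u$, and the other occupies a cell of $v$. No cell holds more than one end. Each end carries an integer \emph{counter}.

At time $0$, every edge $uv$ has one token. Its ends occupy $(u,a)$ and $(v,b)$, where $a$ and $b$ are the port numbers of the edge at $u$ and $v$. All counters are $0$. For $0\le t<T$, round $t$ leads from time $t$ to time $t+1$ as follows.

\begin{enumerate}
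\item For each $i\in[d]$, the end in a cell $(v,z)$ sends a \emph{request with index $i$} to the cell $(v,\sigma_i(z))$. A cell thus receives at most one request with each index.
\item Every cell, occupied or not, sorts its requests by decreasing counter of the sender, breaking ties by index. It \emph{grants} the first $m$ requests and \emph{denies} all others. The position of a granted request in this order is its \emph{rank}.
\item An end is \emph{penalized} if more than $d/4$ of its requests are denied.
\item Every token, with ends in $(u,z)$ and $(v,z')$, is replaced by the following \emph{children}.
\begin{enumerate}
\item For each $r\in[m]$, there is a child with ends in $(u,(z,r))$ and $(v,(z',r))$.
\item For each $i\in[d]$ such that the requests with index $i$ of both ends are granted, with ranks $r$ and $r'$ respectively, there is a child with ends in
\[
(u,(\sigma_i(z),m+r))\qquad\text{and}\qquad(v,(\sigma_i(z'),m+r')).
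\]
\end{enumerate}
The \emph{parent} of an end of a child is the end of the old token at the same vertex. The new end inherits the counter of its parent, increased by $1$ if the parent was penalized.
\end{enumerate}

No two new ends share a cell. Indeed, for $r\in[m]$, the cell $(v,(z,r))$ can only be used by the end in $(v,z)$, and the cell $(v,(z,m+r))$ can only be used by the request of rank $r$ at $(v,z)$.

Every token has at least $m$ and at most $m+d=9m$ children. If neither of its ends is penalized, then at least $d/2$ indices are granted at both ends, so it has at least $5m$ children.

Let $y_t(e)$ be the number of tokens of $e$ at time $t$, divided by $N_t$. The load $y_t(v)$ is the fraction of occupied cells of $v$. Hence, every $y_t$ is a fractional matching, and so is
\[
x_G=\frac1T\sum_{t=0}^{T-1}y_t .
\]
Its values are integer multiples of $1/Q$ for $Q=TN_T$.

\paragraph{Few Ends Are Penalized Too Often}
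Call $v$ \emph{congested} at time $t$ if $y_t(v)>1/16$. Let $c_t(v)$ be the number of times in $\{0,\dots,t-1\}$ at which $v$ is congested. The \emph{excess} of an end at $v$ at time $t$ is its counter minus $c_t(v)$. These notions are used only in the analysis.

\begin{lemma}\label{lem:excess}
For every vertex $v$, every time $t\le T$ and every integer $k\ge0$, at most $9^t\eta^kN_t$ ends at $v$ have excess at least $k$ at time $t$.
\end{lemma}
\begin{proof}
Let $a_t(k)$ be the number of these ends divided by $N_t$. The claim holds for $k=0$, because $a_t(0)\le1$. It holds for $t=0$ and $k\ge1$, because initially every excess is $0$. We now go from $t$ to $t+1$ for $k\ge1$.

Consider an end at $v$ with excess at least $k$ at time $t+1$. There are two possibilities for its parent:
\begin{enumerate}
\item[(i)] it has excess at least $k$ at time $t$, or
\item[(ii)] it has excess $k-1$ at time $t$, it is penalized in round $t$, and $v$ is not congested at time $t$.
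\end{enumerate}
There are $a_t(k)N_t$ ends of the first kind. To count the second kind, assume that $v$ is not congested at time $t$. Let $S\subseteq[N_t]$ be the set of identifiers of the ends at $v$ with excess at least $k-1$. Then $|S|=a_t(k-1)N_t\le N_t/16$.

Suppose that a cell $(v,z)$ denies a request of an end in $S$. Then it grants $m$ requests whose senders have at least the same counter. All these senders are at $v$, so they have at least the same excess and belong to $S$. Together with the denied request, the cell receives more than $m$ requests from $S$. Thus, $z$ is $S$-overloaded. It follows that every penalized end in $S$ has an $S$-crowded identifier. By \cref{lem:crowded}, there are at most $\eta\,a_t(k-1)N_t$ ends of the second kind.

Each end is the parent of at most $9m$ ends, and $N_{t+1}=2mN_t$. Therefore
\[
a_{t+1}(k)\le\tfrac92\bigl(a_t(k)+\eta\,a_t(k-1)\bigr)\le\tfrac92\cdot2\cdot9^t\eta^k=9^{t+1}\eta^k.\qedhere
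\]
\end{proof}

\paragraph{Every Edge Has a Loaded Endpoint}
We can now repeat the argument of \cref{lem:warmup}. Different tokens of the same edge may have different histories, so we follow a random line of descendants.

\begin{lemma}\label{lem:tight}
Every edge has an endpoint $v$ with $x_G(v)>1/128$.
\end{lemma}
\begin{proof}
If $c_T(v)>L=T/8$, then $x_G(v)>\frac18\cdot\frac1{16}$. So assume for contradiction that an edge $e=uv$ has $c_T(u)\le L$ and $c_T(v)\le L$.

Start at the token of $e$ at time $0$, and move $T$ times to a uniformly random child. Let $\omega$ be a token of $e$ at time $T$. Let $h(\omega)$ be the number of rounds in which at least one end of its ancestor was penalized. This is at most the sum of the two counters of $\omega$. Every ancestor of $\omega$ has at least $m$ children, and $T-h(\omega)$ of them have at least $5m$ children. Hence,
\begin{equation}\label{eq:lineage}
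\Pr[\text{we end at }\omega]\le m^{-T}\,5^{-(T-h(\omega))}=\frac{N_0}{N_T}\cdot2^T\cdot5^{-(T-h(\omega))}.
\end{equation}

Call $\omega$ \emph{bad} if one of its ends has excess at least $L$. By \cref{lem:excess}, there are at most $2\cdot9^T\eta^LN_T$ bad tokens. By \eqref{eq:lineage} and $2^L=4N_0$, we end at a bad token with probability at most
\[
2N_0\cdot18^T\eta^L=2N_0\bigl(18^8\cdot2^{-48}\bigr)^L\le2N_0\cdot2^{-8L}<\tfrac12 .
\]

If $\omega$ is not bad, then both of its counters are below $2L$, and so $h(\omega)<4L$. The edge $e$ has at most $N_T$ tokens at time $T$. By \eqref{eq:lineage}, we end at a token that is not bad with probability at most
\[
N_0\cdot2^{8L}\cdot5^{-4L}=N_0\,(256/625)^L\le N_0\cdot2^{-L}=\tfrac14 .
\]
The two probabilities must add up to $1$, a contradiction.
\end{proof}

\section{Evaluating the Process}\label{sec:evaluation}

It remains to prove the second and third part of \cref{thm:core}. We begin with the easier one.

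\begin{lemma}\label{lem:probes}
Each value $x_G(e)$ and each load $x_G(v)$ can be computed with $\Delta^{O(1)}$ probes.
\end{lemma}
\begin{proof}
The \emph{content} of a cell says whether it is occupied and, if so, gives the counter of its end and the cell of the other end of the token. At time $0$, we find the content of a cell with at most $\Delta+1$ probes: one to get the neighbor, and at most $\Delta$ to get the port number at the neighbor.

The outcome of a request in round $t$ is determined by the contents of $d$ cells at time $t$, namely the possible senders of requests to the same cell. To find the content of a cell at time $t+1$, we determine its only possible parent, the outcomes of the $d$ requests of that parent, and the outcome of at most one request of the other end. This takes $O(d^2)=O(1)$ contents at time $t$. So any content costs at most $2^{O(T)}(\Delta+1)$ probes.

To compute $x_G(v)$, or $x_G(e)$ for an edge $e$ at $v$, we inspect all cells of $v$ at all times. There are at most $TN_T=\Delta^{O(1)}$ of them.
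\end{proof}

This recursion stores a cell and some counters on every level. We now remove both costs.

\begin{lemma}\label{lem:space}
The function $G\mapsto x_G$ is computable in logarithmic space.
\end{lemma}
\begin{proof}
The working memory has three parts. The \emph{register} holds a time $t$ and one cell of that time, which takes $O(\log n)$ bits. The \emph{scratch area} has $O(\log n)$ bits, and its contents never have to survive a procedure call. Everything that must survive a call is kept on the \emph{stack}. We show that the stack needs only $O(T)$ bits.

\paragraph{Moves}
We use the following \emph{moves} on the register, none of which changes the vertex. A \emph{shift} applies some $\sigma_i$ or $\sigma_i^{-1}$ to the identifier. The move $\mathrm{up}_r$ replaces the identifier $z$ at time $t$ by $(z,r)$ at time $t+1$, and $\mathrm{down}_r$ is its inverse. A move is described by $O(1)$ bits and can be executed or undone using only the scratch area. A \emph{route} is a sequence of moves.

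\paragraph{Procedures}
We define six procedures. Each is called while the register holds a cell $(v,z)$ of some time $t<T$, and we refer to $t$ as the \emph{time of the call}. All procedures except $\Jump$ restore the register before they return.
\begin{itemize}
\item $\Occ$ returns whether the cell is occupied.
\item $\Jump$, called at an occupied cell, moves the register to the other end of the token. A second call undoes the first.
\item $\Par$, called at an occupied cell with $t\ge1$, returns a route of at most two moves that leads to the parent end.
\item $\Cmp(i,j)$ is called when the cells $(v,\sigma_i^{-1}(z))$ and $(v,\sigma_j^{-1}(z))$ are occupied. It returns the sign of the difference of their counters.
\item $\Rank(i)$ returns the rank of the request with index $i$ at this cell. It returns $\bot$ if there is no such request or if the request is denied.
\item $\Pen$, called at an occupied cell, returns whether its end is penalized in round $t$.
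\end{itemize}

At time $0$, the procedures $\Occ$ and $\Jump$ just read the input. At time $t\ge1$, we implement $\Occ$, $\Jump$ and $\Par$ together. Write the identifier as $(z,r)$, store $r$, and apply $\mathrm{down}_r$.
\begin{itemize}
\item Let $r\le m$. The original cell is occupied exactly if the current cell is, and then the current cell holds the parent. The other end is reached by $\Jump$ followed by $\mathrm{up}_r$.
\item Let $r>m$. Search for an index $i$ with $\Rank(i)=r-m$. If there is none, the original cell is empty. Otherwise, shift by $\sigma_i^{-1}$ to the sender of this request, which is the only possible parent. Then call $\Jump$, shift by $\sigma_i$, and let $r'=\Rank(i)$. The original cell is occupied exactly if $r'\ne\bot$, and then $\mathrm{up}_{m+r'}$ leads to the other end.
\end{itemize}
To restore the register, we retrace these steps. So these three procedures keep $O(1)$ bits on the stack and make calls only at time $t-1$.

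The procedure $\Rank$ sorts the at most $d$ requests using shifts, $\Occ$ and $\Cmp$. The procedure $\Pen$ shifts by each $\sigma_i$ in turn, calls $\Rank(i)$, and shifts back. Both keep $O(1)$ bits on the stack and make calls only at time $t$.

\paragraph{Comparing Two Counters}
At time $0$, $\Cmp$ returns $0$. Let $t\ge1$, and let $a_0$ and $b_0$ be the two ends to be compared. For $1\le k\le t$, let $a_k$ and $b_k$ be their ancestors at time $t-k$. The difference of the two counters is $\delta_1+\dots+\delta_t$, where
\[
\delta_k=\mathbf{1}[a_k\text{ is penalized}]-\mathbf{1}[b_k\text{ is penalized}]\in\{-1,0,1\}.
\]
We keep two routes on the stack. They lead from the cell at which $\Cmp$ was called to $a_k$ and to $b_k$, and they take $O(k+1)$ bits. Following a route in either direction requires no procedure call.

First, for $k=0,\dots,t-1$, we call $\Par$ at $a_k$ and at $b_k$, and we extend the routes accordingly. Next, we set $D=0$ and do the following for $k=t,t-1,\dots,1$.
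\begin{enumerate}
\item Call $\Pen$ at $a_k$ and at $b_k$, and add $\delta_k$ to $D$.
\item If $|D|\ge k$, return the sign of $D$. This is correct, since only $k-1$ terms remain.
\item Otherwise, shorten both routes so that they lead to $a_{k-1}$ and $b_{k-1}$.
\end{enumerate}
If the loop finishes without returning, then $D=0$, and we return $0$. At the start of iteration $k$ we have $|D|\le k$. Hence, whenever $\Cmp$ makes a call at time $t-k$, it keeps $O(k+1)$ bits on the stack. Its only calls at time $t$ are calls to $\Par$.

\paragraph{Size of the Stack}
A chain of nested calls with the same time has length at most four, the longest being $\Pen$, $\Rank$, $\Cmp$, $\Par$. Let $s(t)$ be the largest number of stack bits used during a call at time $t$, including its nested calls. By the above, there is an absolute constant $C$ with $s(0)\le C$ and
\[
s(t)\le\max_{1\le k\le t}\bigl(Ck+s(t-k)\bigr)\qquad\text{for }t\ge1.
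\]
By induction, $s(t)\le C(t+1)=O(\log n)$.

Finally, to compute $x_G(uv)$, we loop over all $t<T$ and $z\in[N_t]$. We call $\Occ$ and, if the cell is occupied, $\Jump$ at $(u,z)$. Whenever we arrive at the vertex $v$, we add $N_T/N_t$ to a sum. This sum ends up equal to $Q\cdot x_G(uv)$. The loop runs outside the recursion and takes $O(\log n)$ bits.
\end{proof}

\cref{lem:tight,lem:probes,lem:space} together prove \cref{thm:core}.

\section{Vertex Cover}

We now prove the two results on vertex cover, which we restate for convenience.

\coverthm*
\lcathm*

\begin{proof}[Proof of \cref{thm:cover,thm:lca}]
We may assume $\eps\le1$. Let $\gamma=1/\lceil3/\eps\rceil$ and $J=256/\gamma$. Start with $x^0=0$. For $j\ge0$, define
\[
U_j=\{v: x^j(v)>1-\gamma\},\qquad x^{j+1}=x^j+\gamma\cdot x_{G-U_j},
\]
where $x_{G-U_j}$ is given by \cref{thm:core} and is extended by zero to the deleted edges. In each step, the loads in $U_j$ do not change, and all other loads grow by at most $\gamma$. So every $x^j$ is a fractional matching, and $U_0\subseteq U_1\subseteq\cdots$.

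We output $U_J$ and $x^J$. Suppose that an edge $uv$ has no endpoint in $U_J$. Then it belongs to $G-U_j$ for all $j<J$, so each step increases the sum of the loads of $u$ and $v$ by more than $\gamma/128$. This gives $x^J(u)+x^J(v)>2$, which is impossible. Hence, $U_J$ is a vertex cover. Moreover,
\[
|U_J|\le\frac{1}{1-\gamma}\sum_v x^J(v)=\frac{2|x^J|}{1-\gamma}\le(2+\eps)\,|x^J|.
\]
Since no fractional matching is larger than any vertex cover, both outputs are $(2+\eps)$-approximations.

For fixed $\eps$, the construction is a composition of constantly many logspace computable functions. This proves \cref{thm:cover}.

For \cref{thm:lca}, let $P_j\ge1$ bound the number of probes needed to compute a value or a load of $x^j$. One probe to $G-U_j$ can be simulated with at most $2P_j+1$ probes to $G$. By \cref{thm:core}, we can therefore take $P_{j+1}=\Delta^{O(1)}P_j$. This gives $P_J=\Delta^{O(1/\eps)}$.
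\end{proof}

\section{Maximum Matching}\label{sec:matching}

\matchingthm*

The remaining steps use known techniques. We first round $x_G$ with pairwise independence, in the style of \cite{Lub86}.

\begin{lemma}\label{lem:round}
There is a deterministic logspace algorithm $\Match$ that, given any graph $G$, outputs a matching of size at least $c\,\nu(G)$, where $c=2^{-12}$.
\end{lemma}
\begin{proof}
Assume that $G$ has an edge, and let $x=x_G$ and $\nu=\nu(G)\ge1$. Every edge of a maximum matching has an endpoint of load above $1/128$. Hence, $|x|\ge\nu/256$.

Find a prime $p$ with $2^{11}|E|\le p\le2^{12}|E|$, and identify the edges with distinct elements of $\{0,\dots,p-1\}$. For a seed $(a,b)\in\mathbb{F}_p^2$, \emph{mark} an edge $e$ if
\[
(ae+b)\bmod p<\lfloor p\,x(e)/4\rfloor .
\]
Keep the marked edges that share no endpoint with another marked edge. They form a matching.

For a uniformly random seed, the marks are pairwise independent. An edge $e$ is marked with a probability $q_e\in[x(e)/4-1/p,\;x(e)/4]$. The probabilities of the edges adjacent to $e$ add up to at most $1/2$, so $e$ is kept with probability at least $q_e/2$. The expected size of the matching is thus at least
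\[
\frac{|x|}{8}-\frac{|E|}{2p}\ge\frac{\nu}{2^{11}}-\frac{1}{2^{12}}\ge c\,\nu .
\]
We try all $p^2$ seeds and output the largest matching.
\end{proof}

Next, we find many short augmenting paths. An \emph{$r$-layered graph} has disjoint vertex sets $V_0,\dots,V_r$, and its edges join consecutive sets. A \emph{crossing} is a path $v_0v_1\dots v_r$ with $v_i\in V_i$ for all $i$. The following lemma is a logspace version of an argument of McGregor \cite{McG05}. We include its proof in \cref{sec:appendix}.

\begin{lemma}\label{lem:layered}
For every integer $r\ge1$ and every $\delta>0$, there are a constant $\beta=\beta(r,\delta)>0$ and a deterministic logspace algorithm that outputs vertex-disjoint crossings of a given $r$-layered graph, with the following guarantee for every $s>0$. If $|V_i|\le s$ for all $0<i<r$ and the graph has at least $\delta s$ vertex-disjoint crossings, then the algorithm outputs at least $\beta s$ crossings.
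\end{lemma}

\begin{proof}[Proof of \cref{thm:matching}]
Let $\nu=\nu(G)\ge1$ and $k=\lceil2/\eps\rceil$. We describe a logspace \emph{improvement step}. It maps a nonempty matching $M$ to a matching that is at least as large. If $|M|<(1-\eps)\nu$, it increases the size by a factor of at least $1+\gamma$, where $\gamma>0$ depends only on $\eps$. Starting from $\Match(G)$, constantly many such steps then give a matching of size at least $(1-\eps)\nu$, and their composition runs in logarithmic space.

\paragraph{The Improvement Step}
Fix a prime $p\ge\max\{n,2k+2\}$ with $p=O(n)$, and identify the vertices with distinct elements of $\{0,\dots,p-1\}$. For each odd $r\le2k+1$ and each polynomial $g$ of degree at most $r$ over $\mathbb{F}_p$, we build an $r$-layered graph. Give each vertex $v$ the label $g(v)\bmod(r+1)$, where $g(v)$ is read as an integer in $\{0,\dots,p-1\}$.
\begin{itemize}
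\item For $i\in\{0,r\}$, the set $V_i$ consists of the vertices with label $i$ that are not matched by $M$.
\item For $0<i<r$, the set $V_i$ consists of the vertices with label $i$ that are matched by $M$.
\item Between $V_i$ and $V_{i+1}$, we keep the edges of $E\setminus M$ if $i$ is even, and the edges of $M$ if $i$ is odd.
\end{itemize}
Every crossing is an augmenting path for $M$. We run the algorithm of \cref{lem:layered} with
\[
\delta_r=\frac{\eps}{4(k+1)}\,(2r+2)^{-(r+1)}
\]
and augment $M$ along all the crossings it returns. The pair $(r,g)$ is described by $O(\log n)$ bits, so we can try all pairs and output the largest resulting matching.

\paragraph{Progress}
Suppose that $|M|<(1-\eps)\nu$. The symmetric difference of $M$ and a maximum matching contains more than $\eps\nu$ vertex-disjoint augmenting paths. At most $|M|/(k+1)\le\eps\nu/2$ of them contain more than $k$ edges of $M$. So for some odd $r\le2k+1$, at least $\eps\nu/(2(k+1))$ of them have exactly $r$ edges.

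For a uniformly random $g$, the labels of any $r+1$ vertices are independent. Each label has probability at least $\lfloor p/(r+1)\rfloor/p\ge1/(2r+2)$. Thus, each of these paths becomes a crossing with probability at least $(2r+2)^{-(r+1)}$. For some $g$, the layered graph therefore has at least $2\delta_r\nu\ge\delta_r s$ vertex-disjoint crossings, where $s=2|M|$. Its inner layers have at most $s$ vertices each. By \cref{lem:layered}, the matching grows by at least $2\beta(r,\delta_r)|M|$ edges. We can take $\gamma$ to be the minimum of $2\beta(r,\delta_r)$ over all odd $r\le2k+1$.
\end{proof}

\appendix

\section{Deferred Proof from Section~\ref{sec:matching}}\label{sec:appendix}

\begin{proof}[Proof of \cref{lem:layered}]
We use induction on $r$. For $r=1$, vertex-disjoint crossings are just a matching, so \cref{lem:round} gives $\beta(1,\delta)=c\delta$.

Let $r\ge2$. Set $J=\lceil2/(c\delta)\rceil+1$ and $\delta'=\delta/(2J)$. Start with $Y=V_1$, and do the following for $j=1,\dots,J$.
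\begin{enumerate}
\item Run $\Match$ on the bipartite graph between $V_0$ and $Y$. Call the resulting matching $M_j$, and let $Y_j\subseteq Y$ be the set of vertices it matches in $Y$.
\item Run the algorithm for $(r-1,\delta')$ on the layers $Y_j,V_2,\dots,V_r$. Extend each returned crossing by the edge of $M_j$ at its first vertex. This gives vertex-disjoint crossings of the whole graph.
\item Remove $Y_j$ from $Y$.
\end{enumerate}
Output the largest of the $J$ collections. Since $J$ is a constant, this takes logarithmic space.

Fix a collection $\mathcal{P}$ of at least $\delta s$ vertex-disjoint crossings. If some $Y_j$ meets at least $\delta's$ paths of $\mathcal{P}$, then by induction iteration $j$ finds at least $\beta(r-1,\delta')\,s$ crossings.

Suppose instead that every $Y_j$ meets fewer than $\delta's$ paths of $\mathcal{P}$. Then, at the start of every iteration, at least $\delta s-J\delta's=\delta s/2$ paths of $\mathcal{P}$ still meet $Y$. Their first edges form a matching between $V_0$ and $Y$, so $|Y_j|\ge c\delta s/2$ for all $j$. The sets $Y_j$ are disjoint subsets of $V_1$, which gives $|V_1|\ge Jc\delta s/2>s$, a contradiction. Hence, we can take $\beta(r,\delta)=\beta(r-1,\delta')$.
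\end{proof}

\end{document}
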